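\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\epsilon}
\newcommand{\tq}{\tilde q}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Uniform stability of multi-solitons in NLS]{Uniform stability of arbitrarily many solitons in the cubic NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $n$-solitons of the focusing cubic NLS equation on the line are Lipschitz stable in $L^2(\R)$, for all times, with a constant that depends only on $n$ and grows polynomially. Nothing is assumed about the soliton parameters or the size of the perturbation. The constant is $O(n^{5/2})$ in general. For small perturbations it is $O(n)$, and $O(n^{1/2})$ in the time average. The last exponent is optimal; in particular, no constant works for all $n$.
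\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the focusing cubic NLS (nonlinear Schr\"odinger) equation
\begin{equation}\label{NLS}
i\partial_t q+\partial_x^2q+2|q|^2q=0,\qquad (x,t)\in\R\times\R .
\end{equation}
We write $\|\cdot\|$ for the norm of $L^2(\R)$ and $\|\cdot\|_p$ for that of $L^p(\R)$. By Tsutsumi's theorem \cite{Ts}, each $q_0\in L^2(\R)$ generates a global solution, which depends continuously on $q_0$ and conserves the mass $\|q\|^2$.

The spectral problem of Zakharov and Shabat \cite{ZS1} attaches to $q\in L^2(\R)$ a conserved function $a(z)$, analytic in the upper half-plane $\C_+$. Its zeros $z_j=\xi_j+i\eta_j$ are the eigenvalues of $q$. We list them with multiplicity, so that $\eta_1\ge\eta_2\ge\cdots$. As in \cite{KT}, we call $q$ an \emph{$n$-soliton} if
\[
a(z)=\prod_{j=1}^n b_j(z),\qquad b_j(z):=\frac{z-z_j}{z-\bar z_j}.
\]
The set of multi-solitons of order at most $n$, including zero, is denoted by $\M_n$.

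Orbital stability of $n$-solitons in $H^n(\R)$ is due to Kapitula \cite{Kap}. Mizumachi and Pelinovsky \cite{MP} reached $L^2(\R)$ for one soliton with a B\"acklund transformation. Contreras and Pelinovsky \cite{ConP} used the dressing method to bound the $L^2$ distance to an $n$-soliton by $C\e$ for all times, for perturbations of small size $\e$ in a weighted space. The strongest result we know is that of Koch and Tataru \cite{KT}. They remove the weight, allow multiple eigenvalues, and treat the whole NLS hierarchy in $H^s(\R)$, $s>-\frac12$. For asymptotic stability under localized perturbations, see \cite{BJM,CP,Sa}. For related results on the Korteweg--de Vries and Benjamin--Ono equations, see \cite{BKV,KV}.

In the stability theorems just mentioned for \eqref{NLS}, the order $n$ is fixed, the eigenvalues lie in a fixed compact subset of $\C_+$, and $\e$ is below an unspecified threshold. On the other hand, multi-solitons of large order are the standard model for soliton gases and for the nonlinear stage of modulational instability \cite{Su}. It is therefore natural to ask how stable an $n$-soliton is when $n$ is large or its solitons have very different sizes. Removing the solitons one by one leads to a product of $n$ constants, and modulational instability suggests that an exponential loss could be real. We show that it is not. Below, $c$ and $C$ always denote positive \emph{absolute} constants.

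\begin{theorem}\label{main}
Let $q^S$ be any $n$-soliton solution of \eqref{NLS}, let $q$ be the solution with any initial data $q_0\in L^2(\R)$, and put $\e:=\|q_0-q^S(\cdot,0)\|$. There is a multi-soliton solution $q^{S'}$ of order at most $n$ such that
\begin{equation}\label{global}
\|q(\cdot,t)-q^{S'}(\cdot,t)\|\le Cn^{5/2}\e,\qquad t\in\R .
\end{equation}
If $\e^2\le c\,n^{-3}\eta_n(q^S)$, then $q^{S'}$ has order $n$ and
\begin{equation}\label{local}
\|q(\cdot,t)-q^{S'}(\cdot,t)\|\le Cn\e,\qquad t\in\R .
\end{equation}
If $\e$ is sufficiently small, depending only on the eigenvalues of $q^S$, then also
\begin{equation}\label{mean}
\limsup_{T\to\infty}\frac1T\int_0^T\|q(\cdot,t)-q^{S'}(\cdot,t)\|^2\,dt\le Cn\e^2 .
\end{equation}
\end{theorem}

The factor $n$ in \eqref{mean} cannot be improved, even if the comparison multi-soliton may be chosen anew at each time and may have a larger order.

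\begin{theorem}\label{sharp}
For every sufficiently large $n$ there is an $n$-soliton $q^S$ with the following property. There are Schwartz data $q_0$, with $\e=\|q_0-q^S\|>0$ arbitrarily small, whose solutions satisfy
\[
\liminf_{t\to\infty}\ \dist_{L^2}\big(q(\cdot,t),\M_m\big)^2\ge c\,n\e^2\qquad\text{for every } m .
\]
\end{theorem}

Behind Theorem \ref{main} is a quantitative form of the classical inequality $4\sum_j\eta_j\le\|q\|^2$. Define the conserved \emph{mass deficit}
\[
F_n(q):=\|q\|^2-4\sum_{j=1}^n\eta_j(q),
\]
where $\eta_j(q)=0$ if $q$ has fewer than $j$ eigenvalues.

\begin{theorem}\label{deficit}
For all $n\ge1$ and all $q\in L^2(\R)$,
\[
c\,n^{-2}\dist_{L^2}(q,\M_n)^2\le F_n(q)\le Cn^3\dist_{L^2}(q,\M_n)^2 .
\]
If $q^S$ is an $n$-soliton and $\|q-q^S\|^2\le c\,\eta_n(q^S)/n$, then $F_n(q)\le Cn\|q-q^S\|^2$. The factor $n$ in this last bound is optimal.
\end{theorem}

\begin{rem}
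We determine the optimal power of $n$ in the time average, but not in the supremum over time. For small $\e$, the latter lies between $n^{1/2}$ and $n$. We do not claim that the power in \eqref{global} is optimal. Unlike \cite{KT}, we work only in $L^2(\R)$, where all our estimates are invariant under scaling and Galilean transformations.
\end{rem}

\begin{rem}
Polynomial constants also give stability of some states with infinitely many solitons. Suppose that $\|u\|^2=4\sum_{j\ge1}\eta_j(u)$ and $\liminf_n n^2\sum_{j>n}\eta_j(u)=0$, and let $\delta>0$. Then every solution that starts close enough to $u$ in $L^2$ stays within $\delta$ of one multi-soliton solution for all times. To see this, choose $n$ with $n^2F_n(u)\ll\delta^2$, note that $F_n$ is upper semicontinuous by Hurwitz's theorem, and apply \eqref{alltime} below.
\end{rem}

As in \cite{ConP,KT,MP}, we remove the solitons by the dressing method \cite{ZS2} and use the conserved mass of what is left. The new point is to handle all $n$ solitons at once, on the set where their Blaschke product $B$ satisfies $\frac14\le|B|\le\frac12$. There the dressing matrix and its inverse are bounded by absolute constants, and the set has hyperbolic area $O(n)$ wherever the eigenvalues lie. Such use of level sets goes back to Carleson's corona theorem, and area bounds of this kind were used by Dyn'kin \cite{Dy} for rational functions. The example in Theorem \ref{sharp} approximates a plane wave by a multi-soliton through the Taylor coefficients of its Weyl function, in the spirit of Marchenko \cite{Mar}.

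Sections 2--4 set up the dressing transformation for $L^2$ potentials with multiple eigenvalues. This material is essentially known, and we include it in the form we need. Section 5 compares a potential with the multi-soliton that has the same discrete data. Section 6 estimates the mass deficit and proves the stability bounds. Section 7 proves optimality.

\section{Dressing transformation}

Equation \eqref{NLS} is the compatibility condition of the Lax pair
\begin{equation}\label{lax}
\partial_x\psi=U(q)\psi,\qquad
\partial_t\psi=\big(i(|q|^2-2z^2)\sigma_3+2zQ(q)-iQ(\partial_xq)\sigma_3\big)\psi,
\end{equation}
where
\[
U(q)=-iz\sigma_3+Q(q),\qquad Q(q)=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\qquad\sigma_3=\diag(1,-1).
\]
We write $z=\xi+i\eta$, and $e_1,e_2$ for the standard basis of $\C^2$. For $q\in L^2(\R)$ and $z\in\C_+$, the Jost solutions $\psi_-=e^{-izx}(\alpha_-,\beta_-)^T$ and $\psi_+=e^{izx}(\beta_+,\alpha_+)^T$ of the first equation are defined by
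\begin{equation}\label{volterra}
\begin{aligned}
\alpha_-(x)&=1+\int_{-\infty}^xq\beta_-\,dy,&\beta_-(x)&=-\int_{-\infty}^xe^{2iz(x-y)}\bar q\alpha_-\,dy,\\
\alpha_+(x)&=1+\int_x^\infty\bar q\beta_+\,dy,&\beta_+(x)&=-\int_x^\infty e^{2iz(y-x)}q\alpha_+\,dy .
\end{aligned}
\end{equation}
By Young's inequality, these systems are solved by iteration on half-lines where $q$ has mass less than $\eta$. The solutions then extend to $\R$. They are analytic in $z$ and continuous in $q\in L^2$, locally uniformly in $(x,z)$. They are the only solutions with $(\alpha_\pm,\beta_\pm)\to(1,0)$ at $\pm\infty$.

Since $\partial_x(|\alpha_\pm|^2+|\beta_\pm|^2)=\pm4\eta|\beta_\pm|^2$, the columns of the \emph{Jost matrix}
\[
M(x,z):=\begin{pmatrix}\alpha_-&\beta_+\\ \beta_-&\alpha_+\end{pmatrix}=(\psi_-,\psi_+)\,e^{izx\sigma_3}
\]
have length at most one. Hence \eqref{volterra} gives
\begin{equation}\label{jost}
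\|\beta_\pm\|\le\frac{\|q\|}{2\eta},\qquad\|\alpha_\pm-1\|_\infty\le\min\Big(2,\frac{\|q\|^2}{2\eta}\Big).
\end{equation}
The function $a(z):=\det M=\alpha_-(+\infty,z)$ satisfies $|a|\le1$ and tends to $1$ as $\eta\to\infty$. Moreover $1-|a|^2=4\eta\|\beta_-\|^2$, so $a\equiv1$ only if $q=0$.

\begin{prop}\label{one}
Let $q\in L^2(\R)$ and let $w\neq0$ solve $\partial_xw=U(q)w$ at $z=z_1\in\C_+$. Let $P(x)$ be the orthogonal projection onto $w(x)$, and put
\[
D:=I-(1-b_1(z))P,\qquad\hat q:=q+4\eta_1P_{12}.
\]
Then $\hat q\in L^2(\R)$, $\partial_xD=U(\hat q)D-DU(q)$, and
\begin{equation}\label{L1step}
\|\hat q-q\|_1\le\pi+2\min(\|q\|_1,\|\hat q\|_1).
\end{equation}
\begin{itemize}
\item[(a)] If $w$ is parallel to neither of $\psi_\pm(\cdot,z_1)$, then $\hat M=DM$, $\hat a=b_1a$, and $\|\hat q\|^2=\|q\|^2+4\eta_1$.
\item[(b)] If $w$ is parallel to both, then $\hat M=b_1^{-1}DM$, $\hat a=a/b_1$, and $\|\hat q\|^2=\|q\|^2-4\eta_1$.
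\end{itemize}
\end{prop}

\begin{proof}
The equation for $w$ gives
\[
\partial_xP=[Q(q),P]-iz_1(I-P)\sigma_3P+i\bar z_1P\sigma_3(I-P).
\]
The equation for $D$ follows by comparing the constant terms and the residues at $\bar z_1$. Since $|P_{12}|^2=P_{11}(1-P_{11})$, the first diagonal entry reads
\begin{equation}\label{P11}
\partial_xP_{11}=2\re(\bar qP_{12})+4\eta_1|P_{12}|^2=\frac{|\hat q|^2-|q|^2}{4\eta_1}.
\end{equation}
As $0\le P_{11}\le1$, this implies $P_{12}\in L^2$. It also implies that $P_{11}$ has limits at $\pm\infty$, each equal to $0$ or $1$. Writing $P_{11}=\cos^2(\vartheta/2)$ with $\vartheta\in[0,\pi]$, we get from \eqref{P11}
\[
4\eta_1|P_{12}|\le-\partial_x\vartheta+2|q|,\qquad4\eta_1|P_{12}|\le\partial_x\vartheta+2|\hat q|,
\]
which gives \eqref{L1step}.

Because $\partial_x|w|^2=2\eta_1(2P_{11}-1)|w|^2$, we have $P_{11}(+\infty)=0$ exactly when $w$ decays at $+\infty$, that is, when $w\parallel\psi_+$. Likewise $P_{11}(-\infty)=1$ exactly when $w\parallel\psi_-$. This determines the limits of $D$ at $\pm\infty$, and so the normalization of $\hat M$. Integration of \eqref{P11} gives the masses.
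\end{proof}

It is classical that both steps preserve the Schwartz class. They also take smooth solutions of \eqref{NLS} to solutions when $w$ solves both equations in \eqref{lax}; see \cite{ConP,KT}.

For a $2\times2$ matrix $A$, put $A^\dagger:=(\adj A)^*$. This operation is antilinear and multiplicative, and $(A^\dagger)_{12}=-\overline{A_{21}}$.

\begin{prop}\label{many}
Let $q\in L^2(\R)$, and let $B=b_1\cdots b_n$ be any finite Blaschke product that divides $a$. There are a potential $\tq\in L^2(\R)$, with Jost matrix $\tilde M$, and orthogonal projections $P_j(x)$ of rank one such that $\chi:=\prod_{j=1}^n\big(I-(1-b_j)P_j\big)$ satisfies
\begin{equation}\label{dress}
M=\chi\tilde M,\qquad\partial_x\chi=U(q)\chi-\chi U(\tq),\qquad q=\tq+2i\lim_{z\to\infty}z\chi_{12},
\end{equation}
and $\|\tq\|^2=\|q\|^2-4\sum_{j=1}^n\eta_j$. The matrix $\chi$ is a contraction for $z\in\C_+$ and is unitary for $z\in\R$. It satisfies $\det\chi=B$ and $\chi(\bar z)^\dagger=\chi(z)/B(z)$. For $z\in\C_+$,
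\begin{equation}\label{off}
\|\chi_{12}(\cdot,z)\|+\|\chi_{21}(\cdot,z)\|\le C\big(\eta^{-1/2}+\eta^{-1}\|\tq\|\big).
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{one}(b) $n$ times, noting that $b_1D^{-1}=I-(1-b_1)(I-P)$. The algebraic properties of $\chi$ are checked on each factor. For \eqref{off}, put $\nu^2=|\chi_{12}|^2+|\chi_{21}|^2$. The inner product of the two columns of $\chi$ is at most $\sqrt2\,\nu$ in modulus. The differential equation in \eqref{dress} therefore gives
\[
4\eta\nu^2\le\partial_x\big(|\chi e_2|^2-|\chi e_1|^2\big)+4\sqrt2\,|\tq|\,\nu .
\]
Integrate over a finite interval and use the Cauchy--Schwarz inequality.
\end{proof}

In particular, $4\sum_j\eta_j\le\|q\|^2$. If $q$ is an $n$-soliton and $B=a$, then $\tq=0$ and $M=\chi$. By \eqref{L1step} and induction,
\begin{equation}\label{L1}
\|u\|_1\le3^n\pi,\qquad u\in\M_n .
\end{equation}

\section{Time evolution of the dressing transformation}

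Let $B$ be a finite Blaschke product that divides $a=\det(\psi_-,\psi_+)$. Since $\psi_\pm$ do not vanish, there is a function $\gamma$, analytic and nonzero near the zeros of $B$, such that $\psi_--\gamma\psi_+$ is divisible by $B$. This means that the quotient is analytic near the zeros of $B$. The property holds for all $x$ once it holds for one, because the transfer matrix of the first equation in \eqref{lax} is entire in $z$. We call $(B,\gamma)$ \emph{discrete data} of $q$. At a simple zero $z_j$, the value $\gamma(z_j)$ is the usual norming constant.

\begin{prop}\label{time}
Let $q$ be an $L^2$ solution of \eqref{NLS}. Then $a$ does not depend on $t$. If $(B,\gamma)$ are discrete data of $q(\cdot,0)$, then $(B,e^{4iz^2t}\gamma)$ are discrete data of $q(\cdot,t)$. The potentials $\tq(\cdot,t)$ of Proposition \ref{many} form an $L^2$ solution of \eqref{NLS}.
\end{prop}

\begin{proof}
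Put $\Psi(t,z)=M(0,t,z)e^{-2iz^2t\sigma_3}$. For Schwartz solutions, $\Psi$ solves the second equation in \eqref{lax} at $x=0$; see \cite{FT}. So $a$ is conserved, and $\Psi(t,z)\Psi(0,z)^{-1}$ extends to an entire function of $z$.

In general, approximate $q(\cdot,0)$ in $L^2$ by Schwartz data. The corresponding entire functions converge locally uniformly in $\C_+$ away from the zeros of $a$, hence everywhere in $\C_+$ by the maximum principle. Thus $a$ is conserved and $\Psi(t,z)\Psi(0,z)^{-1}$ is analytic in $\C_+$. It follows that $\Psi(t,z)(1,-\gamma)^T$ is divisible by $B$ for all $t$, which is the second claim.

For the last claim, choose eigenvalues of the approximating data that converge to the zeros of $B$. In each removal step the projections converge locally uniformly in $x$ and the masses converge. So the new potentials converge in $L^2$ at each time. A limit of solutions in this sense is a solution, by continuous dependence on the data.
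\end{proof}

\section{Construction of multi-solitons}

\begin{prop}\label{construct}
Let $B$ be a Blaschke product of degree $n$ with $B(\infty)=1$, and let $\gamma$ be analytic and nonzero near its zeros. There is a Schwartz $n$-soliton $q^S$ with discrete data $(B,\gamma)$.

Let $\chi^S$ be its Jost matrix and fix $x$. If $A(z)$ is analytic in $\C_+$ and $Ae^{-izx\sigma_3}(1,-\gamma)^T$ is divisible by $B$, then $A\,\chi^S(x,\cdot)^{-1}$ is analytic in $\C_+$.
\end{prop}

\begin{proof}
Put $B_j=b_1\cdots b_j$ and start from the zero potential. Suppose that a $(j-1)$-soliton with data $(B_{j-1},\gamma)$ has been constructed. Let $w$ be the value of $(\psi_--\gamma\psi_+)/B_{j-1}$ at $z_j$. It solves the spectral problem at $z_j$, with $\det(w,\psi_+)=1$ and $\det(\psi_-,w)=-\gamma(z_j)\ne0$. Proposition \ref{one}(a) then gives a $j$-soliton. It has data $(B_j,\gamma)$ because $D(z_j)w=0$.

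For the second claim, multiply both $A$ and $\chi^S$ on the right by
\[
e^{-izx\sigma_3}\begin{pmatrix}1&0\\-\gamma&1\end{pmatrix}\diag(B^{-1},1).
\]
Both products are analytic near the zeros of $B$, and the second has determinant one.
\end{proof}

\section{Analysis of the neighborhood of multi-solitons}

Let $B$ be a Blaschke product of degree $n\ge1$. Fix once and for all a smooth function $\omega_0:\C\to[0,1]$ that equals $1$ for $|\zeta|\le\frac14$ and $0$ for $|\zeta|\ge\frac12$. Put
\[
\omega:=\omega_0\circ B,\qquad E_B:=\{z\in\C_+:\ \tfrac14\le|B(z)|\le\tfrac12\}.
\]
The function $\omega$ has compact support in $\C_+$, and its derivatives are supported in $E_B$. Area measure is denoted by $dA$.

\begin{prop}\label{area}
We have $|\nabla\omega|\le C/\eta$, $|\Delta\omega|\le C/\eta^2$, and $\int_{E_B}\eta^{-2}\,dA\le Cn$. Moreover,
\begin{equation}\label{strip}
|B(z)|\ge1-\frac{2n\eta}{\min_j\eta_j},\qquad z\in\C_+ .
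\end{equation}
\end{prop}

\begin{proof}
The first two bounds follow from the Schwarz--Pick inequality $|B'|\le1/(2\eta)$. The function $1-|B|^2$ vanishes on $\R$, and $B$ covers the unit disc $n$ times. Hardy's inequality in the variable $\eta$ therefore gives
\[
\int_{\C_+}\frac{(1-|B|^2)^2}{\eta^2}\,dA\le16\int_{\C_+}|B'|^2\,dA=16\pi n .
\]
Finally, \eqref{strip} holds because $|b_j'|\le2/\eta_j$ in $\C_+$.
\end{proof}

In the next proposition, $q\in L^2(\R)$ has discrete data $(B,\gamma)$, and $\tq,\chi$ are given by Proposition \ref{many}. The potential $q^S$ is the $n$-soliton with the same data, and $F:=\|\tq\|^2$.

\begin{prop}\label{near}
{\rm(a)} Without any further assumption, $\|q-q^S\|\le Cn\sqrt F$.

{\rm(b)} If $E_B\subset\{\eta\ge\lambda\}$ and $F\le\lambda$, then $q-q^S=r+e$, where
\[
\|r\|\le C\sqrt{nF},\qquad\|e\|\le CnF\lambda^{-1/2}.
\]

{\rm(c)} The function $r$ in {\rm(b)} also satisfies
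\[
\|r\|_\infty\le K\|\tq\|_\infty,\qquad\tfrac12\sqrt F-K\|\tq\|_\infty\le\|r\|\le2\sqrt F+K\|\tq\|_\infty .
\]
Here $K$ depends only on $n$, on a bound for $\|q\|$, and on a compact subset of $\C_+$ containing the zeros of $B$.
\end{prop}

\begin{proof}
\underline{Step 1: An exact formula.}
Let $Z$ be a matrix function, meromorphic in $\C_+$, with poles only at zeros of $B$. Write $\Res Z$ for the sum of its residues in $\C_+$, and put
\[
\langle Z\rangle:=2i\big(\Res Z+(\Res Z)^\dagger\big)_{12}.
\]
The Cauchy--Green formula gives $\Res Z=-\frac1\pi\int Z\,\bar\partial\omega\,dA$. Hence
\begin{equation}\label{res}
|\langle Z\rangle|\le C\int_{E_B}\big(|Z_{12}|+|Z_{21}|\big)\frac{dA}\eta .
\end{equation}

The rational function $Y=\chi(\chi^S)^{-1}$ satisfies $Y(\infty)=I$ and $Y(\bar z)^\dagger=Y(z)$. So the sum of all its residues, in both half-planes, is $\Res Y+(\Res Y)^\dagger$. By \eqref{dress}, this gives $q-q^S=\tq+\langle Y\rangle$. On the other hand, $\chi\tilde M(\chi^S)^{-1}=M(\chi^S)^{-1}$ has no poles in $\C_+$, by Proposition \ref{construct}. Therefore
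\begin{equation}\label{formula}
q-q^S=\tq-\big\langle\chi(\tilde M-I)(\chi^S)^{-1}\big\rangle .
\end{equation}

\medskip
\underline{Step 2: Proof of (a).}
Split $\tilde M-I=A_d+A_o$ into its diagonal and off-diagonal parts. On $E_B$, the matrices $\chi$ and $(\chi^S)^{-1}=\adj\chi^S/B$ have norm at most $4$. By \eqref{jost},
\[
\|\chi A_o(\chi^S)^{-1}\|\le C\sqrt F/\eta,\qquad z\in E_B .
\]
Each term in an off-diagonal entry of $\chi A_d(\chi^S)^{-1}$ contains an off-diagonal entry of $\chi$ or of $\chi^S$. By \eqref{jost} and \eqref{off}, these entries have $L^2$ norm at most
\begin{equation}\label{diag}
C\min\Big(1,\frac F\eta\Big)\Big(\frac1{\sqrt\eta}+\frac{\sqrt F}\eta\Big)\le C\frac{\sqrt F}\eta .
\end{equation}
Now (a) follows from \eqref{formula}, \eqref{res}, Minkowski's inequality and Proposition \ref{area}.

\medskip
\underline{Step 3: Proof of (b).}
Let $L$ be the part of $A_o$ that is linear in $\tq$. It is obtained by replacing $\alpha_\pm$ with $1$ in the formulas \eqref{volterra} for $\beta_\pm$. Define
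\[
r:=\tq-\langle\chi L(\chi^S)^{-1}\rangle,\qquad e:=q-q^S-r .
\]
We have $\|A_o-L\|\le CF^{3/2}/\eta^2$. For $\eta\ge\lambda\ge F$, both this quantity and the left side of \eqref{diag} are at most $CF\lambda^{-1/2}/\eta$. The bound for $e$ follows as in Step 2.

Write $\tq(x)=\int e^{-2ikx}g(k)\,dk$, so that $F=\pi\|g\|^2$. For fixed $\chi$ and $\chi^S$, the function $r$ depends continuously on $g\in L^2$. So we may compute with $g\in L^1\cap L^2$. Then
\[
L(x,z)=\int_\R\frac{H(x,k)}{2i(z-k)}\,dk,\qquad H(x,k)=\begin{pmatrix}0&e^{-2ikx}g(k)\\ e^{2ikx}\bar g(k)&0\end{pmatrix}.
\]
For fixed $k\in\R$, put $Z_k(z)=\chi H(\chi^S)^{-1}/(2i(z-k))$. Since $H^\dagger=-H$, we have $Z_k(\bar z)^\dagger=Z_k(z)$. The sum of all residues of $Z_k$, including the one at $k$, is $H/(2i)$. Hence $\langle Z_k\rangle=H_{12}-(\chi H(\chi^S)^{-1})_{12}|_{z=k}$. Integration in $k$ yields
\begin{equation}\label{symbol}
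r(x)=\int_\R h_1(x,k)e^{-2ikx}g(k)\,dk+\int_\R h_2(x,k)e^{2ikx}\bar g(k)\,dk,
\end{equation}
where $h_1=\chi_{11}\chi^S_{11}/B$ and $h_2=-\chi_{12}\chi^S_{12}/B$.

On the real line all factors of $\chi$ and $(\chi^S)^{-1}$ are unitary. So $h=h_1$ and $h=h_2$ satisfy
\[
|h|\le1,\qquad|\partial_kh|\le2\mu(k),\qquad\text{where}\quad\mu:=\sum_{j=1}^n|b_j'|,\quad\int_\R\mu\,dk=2\pi n .
\]
Cut $\R$ into $n$ intervals $I_m=(k_{m-1},k_m)$ with $\int_{I_m}\mu\,dk=2\pi$. On $I_m$ write
\[
h(x,k)=h(x,k_{m-1})+\int_{k_{m-1}}^k\partial_\kappa h(x,\kappa)\,d\kappa .
\]
By Minkowski's inequality in $\kappa$ and Plancherel's theorem, the contribution of $I_m$ to either integral in \eqref{symbol} has $L^2$ norm at most $(1+4\pi)\sqrt\pi\,\|g\|_{L^2(I_m)}$. Summing over $m$ with the Cauchy--Schwarz inequality gives $\|r\|\le C\sqrt{nF}$.

\medskip
\underline{Step 4: Proof of (c).}
Put $p_0(z)=\prod_j(z-\bar z_j)$. The entries of $p_0\chi$ and $p_0\chi^S$ are polynomials of degree at most $n$. Hence
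\[
h_l(x,k)=\sum_{m=0}^{2n}c_{l,m}(x)\frac{k^m}{|p_0(k)|^2},\qquad l=1,2 .
\]
Each multiplier $k^m/|p_0(k)|^2$ acts by convolution with a measure $\kappa_m$ such that $\int(1+|s|)\,d|\kappa_m|(s)\le K$.

The coefficients of the polynomials are controlled by their values at $z=i,2i,\dots,(n+1)i$. At these points we use \eqref{off} and the identities
\[
\partial_x\chi_{11}=q\chi_{21}+\bar{\tq}\chi_{12},\qquad\partial_x\chi^S_{11}=q^S\chi^S_{21}.
\]
We find that all $c_{l,m}$ are bounded by $K$, that the $c_{1,m}$ have total variation at most $K$, and that
\[
\|c_{2,m}\|+\|\nu\|\le K,\qquad\nu(x):=\sup_{k\in\R}\big(|\chi_{21}(x,k)|+|\chi^S_{21}(x,k)|\big).
\]
It follows that $\|r\|_\infty\le K\|\tq\|_\infty$, and that the second integral in \eqref{symbol} has $L^2$ norm at most $K\|\tq\|_\infty$.

For the first integral, let $\tau>0$ and cut the $x$-axis into at most $1+K/\tau$ intervals $J$ on which every $c_{1,m}$ oscillates by at most $\tau$. Choose a point $x_J\in J$, with $\nu(x_J)\le\frac14$ whenever $|J|>16\|\nu\|^2$. On each $J$, replace $h_1(x,k)$ by $h_1(x_J,k)$. The total error in $L^2(\R)$ is at most $K\tau\sqrt F$, and we fix $\tau$ so that this is at most $\frac14\sqrt F$.

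Let $T_J$ be the Fourier multiplier with symbol $h_1(x_J,\cdot)$. The moment bound on $\kappa_m$ shows that $T_J(1_{\R\setminus J}\tq)$ has norm at most $K\|\tq\|_\infty$ in $L^2(J)$. The same is true of $T_J(1_J\tq)$ in $L^2(\R\setminus J)$. By unitarity, $1-\nu(x_J)^2\le|h_1(x_J,k)|\le1$ for real $k$. On the short intervals, $\|\tq\|_{L^2(J)}\le K\|\tq\|_\infty$. So for every $J$,
\[
\tfrac{15}{16}\|\tq\|_{L^2(J)}-K\|\tq\|_\infty\le\|T_J\tq\|_{L^2(J)}\le\|\tq\|_{L^2(J)}+K\|\tq\|_\infty .
\]
Taking the $\ell^2$ norm over $J$ completes the proof.
\end{proof}

\section{Orbital stability of multi-solitons}

It remains to bound the mass deficit of a perturbed multi-soliton. Individual eigenvalues can be very sensitive to the perturbation, so we estimate only their number and a smoothed sum of their heights.

\begin{prop}\label{upper}
Let $q^S$ be an $n$-soliton, let $q\in L^2(\R)$, and put $\e=\|q-q^S\|$. Then
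\[
F_n(q)\le Cn^3\e^2 .
\]
Put $\lambda=\eta_n(q^S)/(8n)$. If $\e^2\le\lambda/512$, then $F_n(q)\le Cn\e^2$. In this case $q$ has exactly $n$ eigenvalues with $\eta\ge\lambda/2$, and their Blaschke product $\hat B$ satisfies $E_{\hat B}\subset\{\eta\ge\lambda\}$.
\end{prop}

\begin{proof}
Assume $\e>0$. Let $B$ be the Blaschke product of $q^S$, put $\delta=q-q^S$, and let $a_s$ be the function $a$ of the potential $q^S+s\delta$.

\medskip
\underline{Step 1: Dependence on $s$.}
In \eqref{volterra}, replace $q$ and $\bar q$ by $q^S+s\delta$ and $\bar q^S+s\bar\delta$, with $s\in\C$. Then $a_s(z)=\alpha_-(+\infty,z)$ is entire in $s$, and
\[
\partial_x(|\alpha_-|^2+|\beta_-|^2)\le-4\eta|\beta_-|^2+4|\im s|\,|\delta\alpha_-\beta_-|\le\frac{|\im s|^2|\delta|^2}\eta|\alpha_-|^2 .
\]
Thus $|a_s|\le\exp(|\im s|^2\e^2/(2\eta))$. Cauchy's estimates on circles of radius $\sqrt\eta/\e$ give, for $-1\le s\le1$,
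\begin{equation}\label{cauchy}
|\partial_sa_s|\le\frac{2\e}{\sqrt\eta},\qquad|\partial_s^2a_s|\le\frac{4\e^2}\eta,\qquad|a_s-B|\le\frac{2\e}{\sqrt\eta}.
\end{equation}
In particular, $|a_s-B|\le\frac18$ whenever $\eta\ge256\e^2$.

\medskip
\underline{Step 2: At most $n$ eigenvalues of $q$ have $\eta>h_0:=256n\e^2$.}
Suppose that $n+1$ such eigenvalues $\zeta_0,\dots,\zeta_n$ exist, and let $B_*$ be their Blaschke product. The functions $p(z)/\prod_j(z-\bar\zeta_j)$ with $\deg p\le n$ form a space of dimension $n+1$ in the Hardy space $H^2(\C_+)$. This space contains some $f\neq0$ of the form $f=Bf_1$ with $f_1\in H^2$. Put $f^*(z)=\overline{f(\bar z)}$. Then $f_2:=B_*f^*$ lies in $H^2$, and $\|f_1\|=\|f_2\|=\|f\|$ on $\R$.

Let $y=h_0/(4(n+1))$. By \eqref{strip}, $|B_*|\ge\frac12$ for $0\le\eta\le y$. On the line $\R+iy$, the integral of $Bf_1f^*=ff^*$ equals $\|f\|^2$, by a shift of contour. The integral of $a_1f_1f^*=(a_1/B_*)f_1f_2$ is zero, since this function lies in $H^1$. Therefore
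\[
\|f\|^2=\int_{\R+iy}\frac{B-a_1}{B_*}f_1f_2\,dz\le\frac{4\e}{\sqrt y}\|f\|^2 .
\]
This is impossible, since $y\ge32\e^2$.

\medskip
\underline{Step 3: A smoothed deficit.}
Fix a smooth function $\theta:\R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $h\ge256\e^2$, put $\varphi(z)=4\eta\,\omega(z)\theta(\eta/h)$ and
\[
G(s):=\|q^S+s\delta\|^2-\sum_{a_s(z)=0}\varphi(z)=\|q^S+s\delta\|^2-\frac1{2\pi}\int_{\C_+}\Delta\varphi\,\log|a_s|\,dA .
\]
Since $0\le\varphi\le4\eta$, we have $G(s)\ge0$. If $q$ has at most $n$ eigenvalues with $\eta>h$, then
\[
F_n(q)\le G(1)\le2G(0)+\big[G(1)+G(-1)-2G(0)\big].
\]
By Proposition \ref{area}, $|\Delta\varphi|\le C/\eta$. The support of $\Delta\varphi$ lies in the union of $E_B\cap\{\eta\ge2h\}$ and
\[
W:=\{z:\ |B(z)|\le\tfrac12,\ h\le\eta\le2h\}.
\]
On the first set $|a_s|\ge\frac18$, so $|\partial_s^2\log|a_s||\le C\e^2/\eta$ by \eqref{cauchy}. The area bound of Proposition \ref{area} now gives
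\begin{equation}\label{G}
F_n(q)\le2G(0)+Cn\e^2+\frac Ch\max_{s\in\{-1,0,1\}}\int_W\log\frac1{|a_s|}\,dA .
\end{equation}

\medskip
\underline{Step 4: Small perturbations.}
Let $\e^2\le\lambda/512$ and take $h=\lambda/2$. By \eqref{strip}, $|B|\ge\frac34$ for $\eta\le\lambda$. So $W$ is empty and $G(0)=0$. By \eqref{cauchy} and Rouch\'e's theorem, $a_1$ has exactly $n$ zeros in $\{|B|<\frac14\}$ and no other zeros with $\eta\ge h$. Thus \eqref{G} gives $F_n(q)\le Cn\e^2$.

On the line $\eta=\lambda$ we have $|\hat B|\ge|a_1|\ge\frac58$. The maximum principle for $1/\hat B$ extends this bound to the strip $0\le\eta\le\lambda$. Hence $E_{\hat B}\subset\{\eta\ge\lambda\}$.

\medskip
\underline{Step 5: Arbitrary perturbations.}
Take $h=h_0$. Then \eqref{G} holds by Step 2, and $G(0)\le8nh$. Fix $\eta\in[h,2h]$ and consider
\[
X:=\{\xi\in\R:\ |B(\xi+i\eta)|\le\tfrac12\ \text{ or }\ |B(\xi+2i\eta)|\le\tfrac12\}.
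\]
Since $\int_\R\log|b_j(\xi+i\eta)|^{-1}d\xi=2\pi\min(\eta,\eta_j)$, the set $X$ has measure at most $Cnh$. It has at most $2n$ components, because each of the two conditions is a polynomial inequality of degree $2n$ in $\xi$. So the open $h$-neighborhood of $X$ is a union of disjoint intervals $J$ with $|J|\ge2h$ and $\sum|J|\le Cnh$.

Let $\xi_J$ be an endpoint of $J$. Then $\xi_J\notin X$, so $|a_s(\xi_J+2i\eta)|\ge\frac38$. Poisson's inequality for the bounded analytic function $a_s$ gives
\[
1\ge\log\frac1{|a_s(\xi_J+2i\eta)|}\ge\frac1\pi\int_J\frac\eta{(\xi-\xi_J)^2+\eta^2}\log\frac1{|a_s(\xi+i\eta)|}\,d\xi .
\]
Hence $\int_J\log|a_s(\xi+i\eta)|^{-1}d\xi\le C|J|^2/h$, and the sum over $J$ is at most $Cn^2h$. After integration in $\eta$, the last term of \eqref{G} is at most $Cn^2h$. So $F_n(q)\le Cn^2h_0\le Cn^3\e^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\hat B$ be the Blaschke product of the $n$ highest eigenvalues of $q_0$, or of all of them if there are fewer. Let $(\hat B,\gamma)$ be discrete data of $q_0$. Let $q^{S'}$ be the solution of \eqref{NLS} that starts from the multi-soliton with these data; if $\hat B=1$, take $q^{S'}=0$.

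By Proposition \ref{time}, $q(\cdot,t)$ and $q^{S'}(\cdot,t)$ have the same discrete data at every time. Also $\|\tq(\cdot,t)\|^2=F:=F_n(q_0)$. Proposition \ref{near}(a) therefore gives
\begin{equation}\label{alltime}
\|q(\cdot,t)-q^{S'}(\cdot,t)\|\le Cn\sqrt{F_n(q_0)},\qquad t\in\R .
\end{equation}
This and Proposition \ref{upper} prove \eqref{global}.

Now let $\e^2\le c\,n^{-3}\eta_n(q^S)$ with $c$ small. Proposition \ref{upper} gives $F\le Cn\e^2\le\lambda/n$ and $E_{\hat B}\subset\{\eta\ge\lambda\}$. By Proposition \ref{near}(b),
\[
\|q-q^{S'}\|\le C\sqrt{nF}+CnF\lambda^{-1/2}\le C\sqrt{nF}\le Cn\e ,
\]
which is \eqref{local}.

For such $\e$, the zeros of $\hat B$ lie in the fixed compact set $\{|B|\le\frac14\}$, where $B$ is the Blaschke product of $q^S$. So Proposition \ref{near}(b,c) gives
\[
\|q(\cdot,t)-q^{S'}(\cdot,t)\|\le2\sqrt F+K\big(\|\tq(\cdot,t)\|_\infty+F\big),
\]
with $K$ depending only on the eigenvalues of $q^S$. By Proposition \ref{time}, $\tq$ is a solution of mass $F$, and we may assume $F>0$. The Strichartz estimate of the local theory \cite{Ts} gives $\|\tq\|_{L^4(I;L^\infty)}\le C\sqrt F$ on every time interval $I$ of length $cF^{-2}$. So the mean of $\|\tq(\cdot,t)\|_\infty^2$ over $I$ is at most $CF^2$. The left side of \eqref{mean} is thus at most $8F+CK^2F^2$. For small $\e$ this is at most $9F\le Cn\e^2$.
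\end{proof}

\begin{proof}[Proof of Theorem \ref{deficit}]
The lower bound for $F_n$ is \eqref{alltime} at $t=0$. The upper bounds follow from Proposition \ref{upper}, since $F_n\le F_m$ for $m\le n$ and $F_n(q)\le\|q\|^2$. Optimality follows from \eqref{Flow} below.
\end{proof}

\section{Optimality of the estimates}

We construct an $n$-soliton that is almost constant on an interval of length proportional to $n$. For real $k$ near zero, its Jost solution will be a mixture of both Floquet modes of the constant potential. A change of amplitude on this interval then produces radiation coherently along its whole length. For $k\in\R$, the Jost solutions of an integrable potential are understood as boundary values.

\begin{prop}\label{example}
Let $n$ be sufficiently large and put $\ell=n/50$. There is a Schwartz $n$-soliton $q^S$ such that
\[
|q^S(x)-1|\le8e^{-2n/5}\quad(0\le x\le\ell),\qquad|\alpha_-(0,k)|\le2\cdot4^{-n}\quad(-\tfrac14\le k\le\tfrac14).
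\]
\end{prop}

\begin{proof}
For any potential, the ratio $\rho=\beta_-/\alpha_-$ satisfies
\begin{equation}\label{riccati}
\partial_x\rho=2iz\rho-\bar q-q\rho^2 .
\end{equation}
For $q=1$, this equation has the stationary solution
\[
\rho_*(z)=i\big(z-\sqrt{z^2+1}\big)=\sum_{j\ge1}\rho_jz^{-j},\qquad|z|>1 .
\]
Here $2i\rho_1=1$ and $|\rho_j|\le\frac12$, so $|\rho_*|\le\frac12$ for $|z|\ge2$. Define the coprime polynomials
\[
p_1(z)=z^n,\qquad p_2(z)=1+\sum_{j=1}^{n-1}\rho_jz^{n-j}.
\]
Write $p^*(z)=\overline{p(\bar z)}$. Factor $p_1p_1^*+p_2p_2^*=p_0p_0^*$, with $p_0$ monic and all its zeros in the lower half-plane. Put
\[
A=\frac1{p_0}\begin{pmatrix}p_1&-p_2^*\\p_2&p_1^*\end{pmatrix},\qquad B=\det A=\frac{p_0^*}{p_0}.
\]
Neither column of $A$ vanishes in $\C_+$. So there is $\gamma$, analytic and nonzero near the zeros of $B$, such that $A(1,-\gamma)^T$ is divisible by $B$. Let $q^S$ be the $n$-soliton with data $(B,\gamma)$.

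By Proposition \ref{construct}, the rational function $Y=A\chi^S(0,\cdot)^{-1}$ has no poles in $\C_+$. Since $Y(\bar z)^\dagger=Y(z)$, it has no poles at all, and so $Y=I$. Thus $\rho(0,z)=p_2/p_1$. For $|k|\le\frac14$ we have $|p_2(k)|\ge\frac12$, which gives the bound on $\alpha_-(0,k)$.

For general $x$, the first column of $p_0\chi^S$ is a pair of polynomials $p_1(x,z)$, $p_2(x,z)$, with $p_1$ monic of degree $n$. They have no common zero, because $e^{-izx}(p_1,p_2)^T$ solves the linear spectral problem for every $z\in\C$. Also $\rho=p_2/p_1$, and $\bar q^S=2i\lim_{z\to\infty}z\rho$ by \eqref{riccati}.

Put $v=\rho-\rho_*$ and $u(x)=\max_{|z|=2}|v(x,z)|$, so that $u(0)\le2^{1-n}$. Suppose that on some interval $[0,x_0)$ we have $u\le\frac12$ and $p_1(x,\cdot)$ has no zeros in $|z|\ge2$. There Cauchy's estimate gives $|q^S-1|\le4u$. By \eqref{riccati},
\[
\partial_xv=2izv-(\bar q^S-1)-(q^S-1)\rho^2-(\rho+\rho_*)v .
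\]
Hence $|\partial_xv|\le14u$ on $|z|=2$. By Gronwall's inequality, $u(x)\le2^{1-n}e^{14x}\le2e^{-2n/5}$ as long as $x\le\ell$. No zero of $p_1$ can reach the circle $|z|=2$ at $x_0$, since $\rho$ stays bounded there and $p_1,p_2$ have no common zero. By continuity, the estimates hold on all of $[0,\ell]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $q^S$ be given by Proposition \ref{example}, and let $\psi=\psi_-(x,k)$ be its Jost solution for real $|k|\le\frac14$. The spectral problem is unitary for real $k$. So on $[0,\ell]$, up to an error exponentially small in $n$ and a factor of modulus one that depends only on $k$,
\[
\psi(x)=e^{xU(1)}e_2=\cos(\Omega x)\begin{pmatrix}0\\1\end{pmatrix}+\frac{\sin(\Omega x)}\Omega\begin{pmatrix}1\\ik\end{pmatrix},\qquad\Omega=\sqrt{1+k^2}.
\]
For this expression, $\psi_1^2+\psi_2^2$ is periodic in $x$ with mean value $\Omega^{-2}\ge\frac{16}{17}$. Choose $w\in C_c^\infty(0,\ell)$ with $0\le w\le1$ and $w=1$ on $[1,\ell-1]$. For large $n$ we obtain
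\begin{equation}\label{coherent}
\Big|\int_\R w\,(\psi_1^2+\psi_2^2)\,dx\Big|\ge\tfrac34\ell,\qquad|k|\le\tfrac14 .
\end{equation}

Put $q_0=q^S+\sigma w$ with $\sigma>0$ small, so that $\e^2\le\sigma^2\ell$. Let $\phi$ be the left Jost solution of $q_0$. As $x\to+\infty$ it behaves like $(a(k)e^{-ikx},\mathfrak b(k)e^{ikx})^T$, where $|a|^2+|\mathfrak b|^2=1$. By unitarity, $|\phi-\psi|\le\sigma\ell$ for all real $x$ and $k$. Hence $|a-B|\le\sigma\ell$ on $\R$, and then on $\C_+$ by the maximum principle. For small $\sigma$, the function $a$ therefore has exactly $n$ zeros in $\C_+$ and none on $\R$.

We have
\[
\partial_x\det(\psi,\phi)=-\sigma w\,(\psi_1\phi_1+\psi_2\phi_2).
\]
This determinant is $0$ for $x\le0$ and tends to $B(k)\mathfrak b(k)$ at $+\infty$. By \eqref{coherent}, $|\mathfrak b(k)|\ge\sigma\ell/2$ for $|k|\le\frac14$ when $\sigma$ is small. The trace formula \cite{FT,KT} now gives
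\begin{equation}\label{Flow}
F:=F_n(q_0)=\frac1\pi\int_\R\log\frac1{1-|\mathfrak b|^2}\,dk\ge\frac{\sigma^2\ell^2}{8\pi}\ge\frac{n\e^2}{400\pi}.
\end{equation}

Let $q^{S'}$ and $\tq$ be as in the proof of Theorem \ref{main}. Then $\tq$ is a Schwartz solution, and its function $a/\hat B$ has no zeros in the closed upper half-plane. It is known that such solutions satisfy $\|\tq(\cdot,t)\|_\infty=O(t^{-1/2})$ as $t\to\infty$; see \cite{CP}. By Proposition \ref{near}(b,c), we have $q=q^{S'}+r+e$ with
\[
\|e(\cdot,t)\|\le KF,\qquad\lim_{t\to\infty}\|r(\cdot,t)\|_\infty=0,\qquad\liminf_{t\to\infty}\|r(\cdot,t)\|\ge\tfrac12\sqrt F,
\]
where $K$ does not depend on $\sigma$. For every $u\in\M_m$, the bound \eqref{L1} gives
\[
\|q^{S'}-u+r\|^2\ge\|r\|^2-2\|r\|_\infty\|q^{S'}-u\|_1\ge\|r\|^2-2\pi(3^n+3^m)\|r\|_\infty .
\]
Therefore
\[
\liminf_{t\to\infty}\ \dist_{L^2}\big(q(\cdot,t),\M_m\big)\ge\tfrac12\sqrt F-KF .
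\]
Since $F\le Cn\e^2$, the right side is at least $\frac14\sqrt F$ for small $\sigma$. Together with \eqref{Flow}, this proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKV} R. Badreddine, R. Killip, and M. Vi\c{s}an, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$}, arXiv:2606.12951.

\bibitem{BJM} M. Borghese, R. Jenkins, and K. D. T.-R. McLaughlin, \emph{Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 887--920.

\bibitem{ConP} A. Contreras and D. E. Pelinovsky, \emph{Stability of multi-solitons in the cubic NLS equation}, J. Hyperbolic Differ. Equ. 11 (2014), 329--353.

\bibitem{CP} S. Cuccagna and D. E. Pelinovsky, \emph{The asymptotic stability of solitons in the cubic NLS equation on the line}, Appl. Anal. 93 (2014), 791--822.

\bibitem{Dy} E. Dyn'kin, \emph{Inequalities for rational functions}, J. Approx. Theory 91 (1997), 349--367.

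\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 1987.

\bibitem{Kap} T. Kapitula, \emph{On the stability of $N$-solitons in integrable systems}, Nonlinearity 20 (2007), 879--907.

\bibitem{KV} R. Killip and M. Vi\c{s}an, \emph{Orbital stability of KdV multisolitons in $H^{-1}$}, Comm. Math. Phys. 389 (2022), 1445--1473.

\bibitem{KT} H. Koch and D. Tataru, \emph{Multisolitons for the cubic NLS in 1-d and their stability}, Publ. Math. IH\'ES 140 (2024); arXiv:2008.13352.

\bibitem{Mar} V. A. Marchenko, \emph{The Cauchy problem for the KdV equation with non-decreasing initial data}, in: What is Integrability?, Springer, 1991, 273--318.

\bibitem{MP} T. Mizumachi and D. E. Pelinovsky, \emph{B\"acklund transformation and $L^2$-stability of NLS solitons}, Int. Math. Res. Not. (2012), 2034--2067.

\bibitem{Sa} A. Saalmann, \emph{Asymptotic stability of $N$-solitons in the cubic NLS equation}, J. Hyperbolic Differ. Equ. 14 (2017), 455--485.

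\bibitem{Su} P. Suret, S. Randoux, A. Gelash, D. Agafontsev, B. Doyon, and G. El, \emph{Soliton gas: theory, numerics and experiments}, Phys. Rev. E 109 (2024), 061001; arXiv:2304.06541.

\bibitem{Ts} Y. Tsutsumi, \emph{$L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups}, Funkcial. Ekvac. 30 (1987), 115--125.

\bibitem{ZS1} V. E. Zakharov and A. B. Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Soviet Phys. JETP 34 (1972), 62--69.

\bibitem{ZS2} V. E. Zakharov and A. B. Shabat, \emph{Integration of nonlinear equations of mathematical physics by the method of inverse scattering. II}, Funct. Anal. Appl. 13 (1979), 166--174.

\end{thebibliography}

\end{document}
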